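\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Gm}{{\mathbb G}_{\rm m}}
\newcommand{\Cu}{{\mathcal C}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\xg}{{\mathbf x}}
\newcommand{\zg}{{\mathbf z}}
\newcommand{\wg}{{\mathbf w}}
\newcommand{\ug}{{\mathbf u}}
\newcommand{\vg}{{\mathbf v}}
\newcommand{\gb}{{\mathbf g}}
\newcommand{\mg}{{\mathbf m}}
\newcommand{\eg}{{\mathbf e}}
\newcommand{\zetag}{{\boldsymbol\zeta}}
\newcommand{\xig}{{\boldsymbol\xi}}
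\newcommand{\ii}{{\mathrm i}}
\numberwithin{equation}{section}

\title{Almost Linear Degree in Pencils of Power Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Amoroso, Masser and Zannier proved that the solutions $P$ of an equation
$a_1f_1(P)^n+\cdots+a_rf_r(P)^n=0$ on a curve have height bounded independently
of $n$. We find the exponent of growth of their degree. Under a mild condition on
the moduli $|f_i|$, every non-degenerate solution outside a fixed finite set has
degree at least $n\exp(-c\sqrt{\log n\log\log n})$. The exponent $1$ is best
possible. In particular all non-trivial irreducible factors of $(1+t)^n-t^n-1$
have degree $n^{1-o(1)}$. For functions in general position and coefficients of
equal modulus we obtain a linear bound, so that the solutions form a bounded
number of Galois orbits.

The main tool is a lower bound for $|\alpha^n-\beta|$, valid at most conjugates
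of $\alpha$, with an almost optimal dependence on the degree of $\alpha$.
\end{abstract}

\maketitle

\section{Introduction}

We regard $\Qb$ as a subfield of $\C$. Let $\Cu$ be a smooth projective
geometrically irreducible curve over a number field $K$, and write
$d(P)=[K(P):K]$ for $P\in\Cu(\Qb)$. Given $f_1,\ldots,f_r\in K(\Cu)^*$ and
$a_1,\ldots,a_r\in K^*$, we consider the equation
\begin{equation}\label{eq}
a_1f_1(P)^n+\cdots+a_rf_r(P)^n=0.
\end{equation}
A \emph{solution} is a point $P\in\Cu(\Qb)$ which satisfies \eqref{eq} and is not
a zero or pole of any $f_i$. It is \emph{non-degenerate} if no proper subsum
vanishes. Our starting point is the following case of a theorem of Amoroso, Masser
and Zannier.

\begin{theorem}[\cite{AMZ}, Theorem 1.4]\label{AMZ}
Suppose that some $f_i/f_j$ is non-constant. There is $C$ such that, for
$n\geq C$, every non-degenerate solution of \eqref{eq} has height at most $C$.
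\end{theorem}

The classical example, where the bound is due to Beukers \cite{Be}, is
\begin{equation}\label{CM}
(1+t)^n-t^n-1=0.
\end{equation}
In 1903 Mirimanoff \cite{Mi} conjectured that for prime $n$ this polynomial is
irreducible over $\Q$, once the factors $t$, $t+1$ and $t^2+t+1$ are removed.

Irreducibility is the natural explanation for Theorem~\ref{AMZ}. There are $O(n)$
solutions and their heights add up to $O(n)$, so a solution with $\gg n$
conjugates has bounded height. The proof in \cite{AMZ} avoids the degree
altogether, and DeMarco, Ghioca, Krieger, Nguyen, Tucker and Ye \cite{DGKNTY}
single out lower bounds for the degree as the difficult step in problems of this
kind. We are led to the following

\medskip
\noindent{\bf Question}: \emph{How fast does the degree of a solution of
\eqref{eq} grow with $n$?}
\medskip

It is shown in \cite[Example 2]{AMZ}, for generic polynomial recurrences, that
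the degree tends to infinity outside a finite set. The only explicit general
bound that we know in the literature is due to Ostafe and Shparlinski
\cite[Corollary 2.4]{OS}. They work on the line, allow polynomial coefficients,
and assume in effect that no three of the $|f_i|$ agree on an infinite set. They
obtain $\gg(\log n)^{1/4}$ for the degree of the Galois closure. A direct use of
linear forms in logarithms improves this to a fixed power of $n$, about $n^{1/3}$
in the case of \eqref{CM}.

We obtain the true exponent. For $n\geq3$ put
\[
E(n)=\exp\sqrt{\log n\,\log\log n},
\]
so that $E(n)=n^{o(1)}$.

\begin{theorem}\label{main}
Let $r\geq3$ and let $f_i/f_j$ be non-constant for all $i\neq j$. Suppose that
there are only finitely many points of $\Cu(\C)$ at which $\max_i|f_i|$ is
attained by three or more indices. Then there are a finite set
$F\subset\Cu(\Qb)$ and $c>0$ such that, for all $n\geq3$, every non-degenerate
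solution $P\notin F$ of \eqref{eq} satisfies
\[
d(P)\geq n\,E(n)^{-c}.
\]
\end{theorem}

For coprime polynomials the hypotheses can be dropped.

\begin{corollary}\label{poly}
Let $r\geq3$, and let $f_1,\ldots,f_r\in K[t]$ be non-zero and pairwise coprime,
with at most one of them constant. There are $c>0$ and a finite set of polynomials
such that, for $n\geq3$ with $u_n=a_1f_1^n+\cdots+a_rf_r^n\neq0$, every monic
irreducible factor of $u_n$ outside this set has degree at least $nE(n)^{-c}$.
\end{corollary}

There is also a geometric form, which is the counterpart for degrees of
\cite[Corollary 1.3]{AMZ}. Call an irreducible curve in $\Gm^r$ \emph{atoral} if
it lies in no translate of a proper subtorus and if, for any two independent
characters $\chi,\chi'$, it has only finitely many complex points with
$|\chi|=|\chi'|=1$. For $r=2$ the second condition says that the curve meets the
real torus $|x|=|y|=1$ in a finite set. Write $[n]$ for the $n$-th power map.

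\begin{theorem}\label{geom}
Let $X\subset\Gm^r$ be an atoral curve and $V\subsetneq\Gm^r$ a closed
subvariety, both defined over $K$. Suppose that no component of $V$ is a
translate of a subtorus of codimension one. Then there are a finite set
$F\subset X(\Qb)$ and $c>0$ such that $d(P)\geq nE(n)^{-c}$ whenever $n\geq3$,
$P\in X(\Qb)\setminus F$ and $[n]P\in V$.
\end{theorem}

The example $V=\{x_1=1\}$ shows that the restriction on $V$ is needed.

In many cases the factor $E(n)^{-c}$ can be removed. Suppose that the $f_i/f_j$
are non-constant. For distinct $i,j,l$ put
\[
\Gamma_{ij}=\{P\in\Cu(\C): |(f_i/f_j)(P)|=1\},\qquad
\kappa_{ijl}=\partial_{ij}^2\log(f_l/f_j),
\]
where $\partial_{ij}$ is differentiation with respect to $\log(f_i/f_j)$. Thus
$\kappa_{ijl}\in K(\Cu)$. We say that $f_1,\ldots,f_r$ are in \emph{general
position} if
\begin{itemize}
\item[(G1)] $\Gamma_{ij}\cap\Gamma_{lm}$ is finite whenever $\{i,j\}\neq\{l,m\}$;
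\item[(G2)] each $\kappa_{ijl}$ is real at only finitely many points of
$\Gamma_{ij}$.
\end{itemize}
Condition (G2) means that $\arg(f_l/f_j)$ is not an affine function of
$\arg(f_i/f_j)$ along any arc of $\Gamma_{ij}$.

\begin{theorem}\label{linear}
Let $r\geq3$, let $f_1,\ldots,f_r$ be in general position, and let
$|a_1|=\cdots=|a_r|$. Then there are a finite set $F$ and $c>0$ such that every
solution $P\notin F$ of \eqref{eq} satisfies $d(P)\geq n/c$. In particular, for
large $n$ the solutions form a number of Galois orbits which is bounded
independently of $n$.
\end{theorem}

We turn to the proofs. Since a solution has bounded height, its conjugates cannot
cluster near a finite set. So at a positive proportion of them two terms of
\eqref{eq} dominate the others, and these two terms must almost cancel. This
leads to the following statement, which is the heart of the paper. Here $h$ is
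the absolute logarithmic height, and degrees and conjugates are over $\Q$.

\begin{theorem}\label{approx}
Let $\beta\in\Qb^*$ and $0<\rho,\theta\leq1$. There is $c>0$ with the following
property. Let $n\geq3$, and let $\alpha$ be an algebraic number of degree $d$
such that
\begin{equation}\label{close}
0<|\alpha'^{\,n}-\beta|\leq e^{-\theta n}
\end{equation}
for at least $\rho d$ conjugates $\alpha'$ of $\alpha$. Then
\[
d\,(1+h(\alpha))\geq n\,E(n)^{-c}.
\]
\end{theorem}

The exponent is sharp: take $\beta=1$ and $\alpha^n=1+1/\lceil e^n\rceil$. For
$\beta=1$ and bounded height, the estimate of Laurent, Mignotte and Nesterenko
\cite{LMN}, which looks at one conjugate, gives $d\geq n^{1/3-o(1)}$.

To prove Theorem~\ref{approx} we form a point $\zg\in\Gm^k$ out of $k+1$
conjugates of $\alpha$, with $k$ large. Many conjugates of $\zg$ are very close to
$n$-torsion points. In $k$ variables there is a polynomial $G$ of degree
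$d^{1+O(1/k)}$ which vanishes at $\zg$ and at a few of its powers, and whose
coefficients are very small. A norm computation shows that $G$ vanishes at the
nearby torsion points. Such a torsion point has a $q$-th root which is one of its
own Galois conjugates. If $d$ is too small, this forces $G$ to vanish at the
$q$-th roots of $\zg$. Kummer theory then divides the degree of $G$ by $q$
without enlarging its coefficients, and we have an infinite descent. No zero
estimate is needed.

Several ingredients have earlier sources. Tuples of conjugates were used in
diophantine approximation by Wirsing \cite{Wi}, and for Lehmer's problem by
Amoroso and David \cite{AD} and Amoroso and Masser \cite{AM}. Descent by Kummer
theory goes back to Baker and Stark \cite{BaSt}. The Galois action on torsion
points is used as in the work of Beukers and Smyth \cite{BeSm}, and the treatment
of conjugates whose ratio is a root of unity follows Rausch \cite{Ra}. The
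hypothesis on three equal moduli is that of \cite{OS} and \cite{PS}.
Theorem~\ref{linear} resembles the non-reciprocal case of Schinzel's theory of
lacunary polynomials \cite{Sc}, and its proof uses Jarn\'ik's argument \cite{Ja}
on lattice points on convex arcs.

\subsection{Plan of the paper}
Section~\ref{app} contains examples and describes what we have not proved.
Section~\ref{auxi} collects the lemmas. In Section~\ref{core} we carry out the
descent and prove Theorem~\ref{approx}. In Section~\ref{deduce} we deduce
Theorem~\ref{main}, Corollary~\ref{poly} and Theorem~\ref{geom}.
Theorem~\ref{linear} is proved in Section~\ref{lin}.

\section{Applications and further remarks}\label{app}

\subsection{Three examples}

\emph{Example 1: The Cauchy--Mirimanoff polynomials.} Irreducibility of the
non-trivial part of \eqref{CM} has been proved for various composite $n$, and for
prime $n$ factors of some small degrees have been excluded; see
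\cite{He,Tz,Ir,Na,KH}. We obtain the following for all $n\geq3$, with an absolute
constant $c$.

\medskip
\emph{Every monic irreducible factor of $(1+t)^n-t^n-1$ over $\Q$, other than
$t$, $t+1$ and $t^2+t+1$, has degree at least $nE(n)^{-c}$. So there are
$n^{o(1)}$ irreducible factors.}
\medskip

Indeed, Corollary~\ref{poly} gives this apart from finitely many factors. Suppose
that $\xi\neq0,-1$ is a root for infinitely many $n$. The equation $x-y=1$ has
finitely many solutions in a finitely generated group \cite[Chapter 5]{BG}, so
$\xi$ and $1+\xi$ are roots of unity. Hence $\xi^2+\xi+1=0$. The other exceptional
factors therefore occur for only finitely many $n$, and we absorb these into $c$.

\medskip
\emph{Example 2: The examples of \cite{AMZ}.} Corollary~\ref{poly} applies to
$t^n+(1-t)^n+(1+t)^n-1$. Theorem~\ref{main} applies to
\[
(t-u)^n+\omega(t-\omega u)^n+\omega^2(t-\omega^2u)^n=0,\qquad u^3=t^3-1,
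\]
where $\omega$ is a primitive cube root of unity. Here the three moduli agree
only when $t/u$ is $0$ or $\infty$.

\medskip
\emph{Example 3: Boundedly many factors.} Let $r\geq3$, and let $c_1,\ldots,c_r$
be integers such that the sums $c_i+c_j$ with $i\leq j$ are pairwise distinct.

\medskip
\emph{For large $n$, the number of distinct monic irreducible factors of
$\pm(t-c_1)^n\pm\cdots\pm(t-c_r)^n$ over $\Q$ is bounded independently of $n$.}
\medskip

The simplest case is $t^n+(t-1)^n+(t-3)^n$. For the proof take $f_i=t-c_i$. The
sets $\Gamma_{ij}$ are distinct vertical lines, completed by $\infty$, so (G1)
holds. Further, $f_l/f_j$ is a constant multiple of $1+w$, where
\[
w=\frac{c_l-c_j}{c_i-c_l}\cdot\frac{f_i}{f_j}.
\]
Hence $1/\kappa_{ijl}=w+2+1/w$. On $\Gamma_{ij}$ the modulus $|w|$ is a constant
different from $1$, so $\kappa_{ijl}$ is real only where $w$ is real. This gives
(G2), and Theorem~\ref{linear} applies.

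\subsection{Skolem's problem and Fermat curves}
Theorem~\ref{main} can be read as a bound for the zeros of a specialized
recurrence. If $P\notin F$ and \eqref{eq} holds without vanishing subsums, then
$n\leq d(P)^{1+o(1)}$. The corresponding bound in \cite[Theorem 2.1]{OS} is
$\exp(CD^4)$, with $D$ the degree of the Galois closure. Decidability of Skolem's
problem in general has recently been announced \cite{Sk1,Sk2}. The issue here is
the dependence on the degree, and we do not use these works.

Take $V=\{x+y=1\}$ in Theorem~\ref{geom}. We find that an atoral plane curve meets
the Fermat curve $x^n+y^n=1$ only in points of degree $n^{1-o(1)}$, apart from a
finite set independent of $n$. This is evidence for the expectation of Debarre and
Klassen \cite{DK} that points of low degree on Fermat curves are very rare.

\subsection{What remains open}
We do not prove Mirimanoff's conjecture. We do not even bound the number of
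factors of \eqref{CM} by a constant, because (G2) fails there.

The method also needs constant coefficients, and so it does not reach the
subgroups of arbitrary rank in \cite{AMZ}. If the $a_i$ are rational functions,
the height is still bounded and the argument of Section~\ref{deduce} still leads
to \eqref{close}. But $\beta$ now varies with the conjugate, and
Lemma~\ref{matveev} gives only $d(P)\gg(n/\log n)^{1/5}$.

Finally, we have no result when three terms dominate along an arc, and none on
the abelian analogues raised in \cite[Section 2.3]{AMZ}.

\section{Notation and auxiliary results}\label{auxi}

The letter $c$ denotes a positive constant which depends only on the fixed data
and may change from line to line. In the proofs we may assume that $n$ is large,
since $nE(n)^{-c}\leq1$ for any given $n\geq3$ once $c$ is large enough. We may
also replace $K$ by a finite extension.

For $\zg\in\Qb^k$ we write $\deg\zg=[\Q(\zg):\Q]$. Powers, products and
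exponentials of vectors are taken coordinatewise, while
$\xg^\mg=x_1^{m_1}\cdots x_k^{m_k}$ for $\mg\in\Z^k$. The sup norm is $|\cdot|$.
The \emph{length} of a polynomial is the sum of the moduli of its coefficients.

\subsection{Heights and conjugates}
Conjugates of numbers and of vectors are taken over $\Q$. Conjugates of points of
$\Cu$ are taken over $K$. We shall use the following remark without comment. Let
$f\in K(\Cu)$, and suppose that $f(P')$ has some property for a proportion $\rho$
of the conjugates $P'$ of $P$. Then a proportion at least $\rho/[K:\Q]$ of the
conjugates of $f(P)$ have that property.

\begin{lemma}\label{liouville}
Let $\lambda,p>0$.
\begin{itemize}
\item[(i)] Let $\wg\in\Qb^k$ and $G\in\Z[\xg]$. If $|G(\wg')|\leq e^{-\lambda}$
for at least $p\deg\wg$ conjugates $\wg'$, and $h(G(\wg))<p\lambda$, then
$G(\wg)=0$.
\item[(ii)] Let $\alpha$ have degree $d$, and let $G$ be $x-y$ or $xy-1$. The
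number of pairs of conjugates of $\alpha$ with
$0<|G(\alpha',\alpha'')|\leq e^{-\lambda}$ is at most
$d^2(2h(\alpha)+1)/\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\gamma\in\Qb^*$, the mean of $\log^+|\gamma'|^{-1}$ over the conjugates
$\gamma'$ is at most $h(1/\gamma)=h(\gamma)$. This gives (i). For (ii), split the
pairs into Galois orbits and use $h(G(\alpha',\alpha''))\leq2h(\alpha)+\log2$.
\end{proof}

\begin{lemma}\label{spread}
Let $S\subset\Cu(\C)$ be finite and let $C>0$. There are an open neighbourhood
$\cU$ of $S$ and a finite set $F$ such that every $P\in\Cu(\Qb)\setminus F$ of
height at most $C$ has at least half of its conjugates outside $\cU$.
\end{lemma}

\begin{proof}
We may assume $S\neq\emptyset$. Choose a non-constant $t\in K(\Cu)$ without poles
in $S$. Let $\cU$ be the set where $|t-t(s)|<\varepsilon$ for some $s\in S$. The
number $\tau=t(P)$ has height at most some $C'$, independent of $P$ and
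$\varepsilon$. Put $d=\deg\tau$ and $\delta=1/(2|S|[K:\Q])$.

Suppose that more than half of the conjugates of $P$ lie in $\cU$. Then at least
$\delta d$ conjugates of $\tau$ lie in one disc of radius $\varepsilon$. If
$d\geq2/\delta$, there are at least $\delta^2d^2/2$ pairs with
$0<|\tau'-\tau''|<2\varepsilon$. This contradicts Lemma~\ref{liouville}(ii) when
$\varepsilon$ is small in terms of $\delta$ and $C'$. So $d<2/\delta$, and $P$
lies in a finite set by Northcott's theorem.
\end{proof}

The next two lemmas are quoted. The first is Siegel's lemma in the form of
\cite[Theorem 2.9.19]{BG}.

\begin{lemma}\label{siegel}
Consider $M$ non-zero linear forms in $N>\Delta M$ variables, with coefficients
in a number field of degree $\Delta$, each of projective height at most $\eta$.
They have a common zero $\vg\in\Z^N\setminus\{0\}$ with
\[
\log|\vg|\leq\frac{\Delta M}{N-\Delta M}\Bigl(\eta+\frac12\log N\Bigr).
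\]
\end{lemma}

The second is a weak form of Matveev's theorem \cite{Ma}; see also
\cite[Theorem 9.4]{BMS}. In the proof of Theorem~\ref{approx} it is needed only in
a degenerate case.

\begin{lemma}\label{matveev}
There is an absolute constant $c$ with the following property. Let
$\gamma_1,\gamma_2$ be non-zero elements of a number field of degree at most
$\nu$. Let $B\geq3$, and let $b_1,b_2$ be integers with $|b_i|\leq B$ and
$\gamma_1^{b_1}\gamma_2^{b_2}\neq1$. Then
\[
\log|\gamma_1^{b_1}\gamma_2^{b_2}-1|\geq
-c\,\nu^5(1+h(\gamma_1))(1+h(\gamma_2))\log B.
\]
\end{lemma}

\subsection{Multiplicative independence}

\begin{lemma}\label{kummer}
Let $\zg\in\Gm^k(\Qb)$ have multiplicatively independent coordinates. Put
$\Delta=\deg\zg$ and $H=1+\sum_ih(z_i)$. There is a positive integer
$I\leq(cH\Delta^2)^k$, with $c$ absolute, such that
\[
[\Q(\wg):\Q(\zg)]=q^k
\]
for every prime $q\nmid I$ and every $\wg$ with $\wg^q=\zg$.
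\end{lemma}

\begin{proof}
Put $K_0=\Q(\zg)$. Let $\Gamma$ be the group generated by the $z_i$ and the roots
of unity in $K_0$. Let $\Gamma'$ be the group of elements of $K_0^*$ having a
positive power in $\Gamma$. Modulo torsion, we identify $\Gamma$ with $\Z^k$ and
$\Gamma'$ with a subgroup of $\Q^k$. The element corresponding to $\vg\in\Q^k$ has
height at most $H|\vg|$. By Dobrowolski's theorem \cite{Do}, a non-torsion element
of $K_0^*$ has height at least $1/(c\Delta^2)$. So distinct points of this
subgroup of $\Q^k$ are at distance at least $1/(cH\Delta^2)$. Counting its points
in $[0,1)^k$ gives $I:=[\Gamma':\Gamma]\leq(cH\Delta^2)^k$.

Let $q\nmid I$ be prime, and suppose that $\zg^\mg=y^q$ with $y\in K_0$. Then
$y\in\Gamma'$ and $y^q\in\Gamma$, so $y\in\Gamma$ and $\mg\in q\Z^k$. Thus the
$z_i$ are independent modulo $q$-th powers in $K_0$. Taking norms, we see that
they remain so in $K_0(\mu_q)$, whose degree over $K_0$ is prime to $q$. Kummer
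theory gives $[K_0(\mu_q,\wg):K_0(\mu_q)]=q^k$, and the lemma follows.
\end{proof}

\begin{lemma}\label{orbit}
Let $\Omega$ be a finite orbit of a group acting linearly on a $\Q$-vector space.
Let $R$ be the largest number of affinely independent elements of $\Omega$. Then
\begin{itemize}
\item[(i)] $|\Omega|\leq(2R)!$;
\item[(ii)] the affine span of any $j$ elements of $\Omega$ contains at most
$j|\Omega|/R$ elements of $\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
The linear span of $\Omega$ has dimension $m\leq R$, and the group acts on it
through a finite subgroup of $\mathrm{GL}_m(\Q)$. By Minkowski's theorem
\cite{Se}, a prime $\ell$ divides the order of this subgroup to a power at most
$\sum_{i\geq0}\lfloor m/(\ell^i(\ell-1))\rfloor$. So the order divides $(2m)!$,
which proves (i).

For (ii), let $\Omega'$ be the part of $\Omega$ in the given affine span, and let
$B\subseteq\Omega$ consist of $R$ affinely independent elements. We have
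$|gB\cap\Omega'|\leq j$ for each $g$ in the finite group. By transitivity, the
mean of the left side over $g$ is $R|\Omega'|/|\Omega|$.
\end{proof}

\section{Proof of Theorem~\ref{approx}}\label{core}

We first treat simultaneous approximation by roots of unity.

\begin{proposition}\label{descent}
Let $0<\theta\leq1$, and let $n$ be sufficiently large in terms of $\theta$. Let
$2\leq k\leq\sqrt{\log n}$ and $0<p\leq1$. Let $\zg\in\Gm^k(\Qb)$ have
multiplicatively independent coordinates, and put $\Delta=\deg\zg$ and
$H=1+\sum_ih(z_i)$. Suppose that at least $p\Delta$ conjugates $\zg'$ of $\zg$
satisfy
\begin{equation}\label{good}
\max_i|z_i'^{\,n}-1|\leq e^{-\theta n}.
\end{equation}
Then
\[
H(\Delta H)^{1/(k-1)}\geq p\,n\,(\log n)^{-8k}.
\]
\end{proposition}

\begin{proof}
Suppose on the contrary that
\begin{equation}\label{contra}
1\leq H(\Delta H)^{1/(k-1)}<p\,n\,(\log n)^{-8k}.
\end{equation}
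In particular $H\leq n$ and $\Delta\leq n^{k-1}$.

\medskip\noindent{\bf The parameters.}
The integer $I$ of Lemma~\ref{kummer} satisfies $\log(nI)\leq c(\log n)^2$. So by
Chebyshev's estimates there is a prime $q\leq(\log n)^3$ which does not divide
$nI$. Fix $\wg$ with $\wg^q=\zg$. Then
\begin{equation}\label{degw}
[\Q(\wg):\Q(\zg)]=q^k.
\end{equation}

Put $A=(\log n)^2$. Let $\cA$ be the set of primes up to $A$ which do not divide
$nq$, and let $M=|\cA|$. For large $n$ we have
\begin{equation}\label{M}
A\geq M\geq\frac{(\log n)^2}{3\log\log n}>\frac{4k\log n}{\theta}.
\end{equation}
Finally put $L=\lceil(2A^2\Delta H)^{1/(k-1)}\rceil$. Then
$L\leq4A^2(\Delta H)^{1/(k-1)}$, so \eqref{contra} gives
\begin{equation}\label{L}
LAH\leq4pn(\log n)^{6-8k}.
\end{equation}
In particular $4kLA\leq n$.

\medskip\noindent{\bf The auxiliary polynomial.}
Let $\cG$ be the set of non-zero $G\in\Z[x_1,\ldots,x_k]$, of degree less than $L$
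in each variable and of length at most $n^{2k}$, such that
\[
G(\zg^a)=0\qquad\text{for all }a\in\cA.
\]
We claim that $\cG$ is not empty. There are $M$ linear conditions on $L^k$
unknowns. Each has coefficients in $\Q(\zg)$ and height at most $LAH$. By the
choice of $L$ we have $L^k\geq2\Delta M\cdot LAH$, and hence
\[
\frac{\Delta M}{L^k-\Delta M}\leq\frac1{LAH}.
\]
Lemma~\ref{siegel} gives a solution with coefficients of modulus at most
$eL^{k/2}$. Its length is at most $eL^{3k/2}\leq n^{2k}$, as claimed.

Choose $G\in\cG$ of least total degree. It is not constant, since it has a zero.

We record a continuity estimate. Let $\xig\in\C^k$ have coordinates of modulus
$1$, and let $|\vg|\leq2Ae^{-\theta n}/n$. For each monomial $\xg^\mg$ of $G$ we
have $|\mg\cdot\vg|\leq kL|\vg|\leq e^{-\theta n}/2$. Therefore
\begin{equation}\label{cont}
|G(\xig\exp\vg)-G(\xig)|\leq n^{2k}e^{-\theta n}\leq e^{-\theta n/2}.
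\end{equation}

\medskip\noindent{\bf First step: $G$ vanishes at torsion points.}
Let $\zg'$ be a conjugate satisfying \eqref{good}. We can write
\begin{equation}\label{zeta}
\zg'=\zetag\exp\ug,\qquad \zetag\in\mu_n^k,\qquad |\ug|\leq2e^{-\theta n}/n.
\end{equation}
For $a\in\cA$ we have $G(\zg'^a)=0$. So \eqref{cont} gives
$|G(\zetag^a)|\leq e^{-\theta n/2}$.

The norm of the algebraic integer $G(\zetag)$ from $\Q(\mu_n)$ to $\Q$ is the
product of the $G(\zetag^b)$ over $b\in(\Z/n\Z)^*$. Every factor has modulus at
most $n^{2k}$. The elements of $\cA$ give $M$ distinct classes $b$. So the norm
has modulus at most
\[
e^{-M\theta n/2}\,n^{2kn},
\]
which is less than $1$ by \eqref{M}. Hence $G(\zetag)=0$, and by conjugation
\begin{equation}\label{tors}
G(\zetag^b)=0\qquad\text{for all $b$ prime to $n$.}
\end{equation}

\medskip\noindent{\bf Second step: $G$ vanishes at $q$-th roots.}
By \eqref{degw} the point $\wg$ has $q^k\Delta$ conjugates. Each is a $q$-th root
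of a conjugate of $\zg$, and there are exactly $q^k\Delta$ such roots. So every
$q$-th root of every conjugate of $\zg$ is a conjugate of $\wg$.

Choose $q'$ with $qq'\equiv1\pmod n$. For $\zg'$ as in \eqref{zeta}, put
\[
\wg'=\zetag^{q'}\exp(\ug/q).
\]
This is a $q$-th root of $\zg'$, and hence a conjugate of $\wg$. Different $\zg'$
give different $\wg'$, so we obtain at least $pq^{-k}\deg\wg$ conjugates.

Let $a\in\cA$. By \eqref{tors} we have $G(\zetag^{aq'})=0$. So \eqref{cont} gives
$|G(\wg'^a)|\leq e^{-\theta n/2}$ for all these conjugates. On the other hand,
\eqref{contra} and \eqref{L} give
\[
h(G(\wg^a))\leq2k\log n+LAH\leq6pn(\log n)^{6-8k}.
\]
Since $6-8k\leq-3k-4$ and $q\leq(\log n)^3$, this is less than
$pq^{-k}\theta n/2$ for large $n$. By Lemma~\ref{liouville}(i),
\begin{equation}\label{root}
G(\wg^a)=0\qquad\text{for all }a\in\cA.
\end{equation}

\medskip\noindent{\bf Third step: the descent.}
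Sort the monomials of $G$ by their exponents modulo $q$:
\[
G(\xg)=\sum_{\eg\in\{0,\ldots,q-1\}^k}\xg^\eg\,G_\eg(x_1^q,\ldots,x_k^q).
\]
Then \eqref{root} reads $\sum_\eg\wg^{a\eg}G_\eg(\zg^a)=0$. As $q\nmid a$, the
vectors $a\eg$ represent all classes modulo $q$. By \eqref{degw}, the numbers
$\wg^{a\eg}$ are therefore linearly independent over $\Q(\zg)$. Thus
$G_\eg(\zg^a)=0$ for all $\eg$ and all $a\in\cA$.

Some $G_\eg$ is non-zero. Its partial degrees and its length do not exceed those
of $G$, so it belongs to $\cG$. Its total degree is at most $(\deg G)/q<\deg G$.
This contradicts the choice of $G$.
\end{proof}

\begin{proof}[Deduction of Theorem~\ref{approx}]
Put $T=d(1+h(\alpha))$. We may assume that $n$ is large and that $T\leq n$. Then
$\alpha\neq0$. Call a conjugate of $\alpha$ \emph{good} if it satisfies
\eqref{close}. We may assume that $\alpha$ itself is good. Put
\[
k=\Bigl\lfloor\sqrt{\log n/\log\log n}\Bigr\rfloor .
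\]

Let $\Omega$ be the Galois orbit of the class of $\alpha$ in the $\Q$-vector space
$\Qb^*/\text{torsion}$. Put $s=|\Omega|$. Each class in $\Omega$ contains $m=d/s$
conjugates of $\alpha$. Let $R$ be as in Lemma~\ref{orbit}.

\medskip\noindent{\bf Case 1: $R\geq2k/\rho$.}
By Lemma~\ref{orbit}(ii), the affine span of at most $k$ classes contains the
classes of at most $\rho d/2$ conjugates. Choosing one entry at a time, we find at
least $(\rho d/2)^{k+1}$ tuples $(\alpha_0,\ldots,\alpha_k)$ of good conjugates
with affinely independent classes.

The set of all $(k+1)$-tuples of conjugates with affinely independent classes is
Galois stable, and it has at most $d^{k+1}$ elements. So in one of its Galois
orbits a proportion at least $p=(\rho/2)^{k+1}$ of the tuples have all entries
good. Take a tuple in this orbit and put
\[
\zg=(\alpha_1/\alpha_0,\ldots,\alpha_k/\alpha_0).
\]
The coordinates of $\zg$ are multiplicatively independent. In the notation of
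Proposition~\ref{descent}, we have $\Delta\leq d^{k+1}$ and
$H\leq2k(1+h(\alpha))$. A tuple of good conjugates gives
\[
|(\alpha_i'/\alpha_0')^n-1|\leq4e^{-\theta n}/|\beta|\leq e^{-\theta n/2}.
\]
So the proposition applies, with $\theta/2$ in place of $\theta$. It gives
\[
p\,n(\log n)^{-8k}\leq(dH)^{(k+1)/(k-1)}\leq(2k)^3\,T\,n^{2/(k-1)}.
\]
For large $n$ we have $(\log n)^{k}\leq E(n)$ and $n^{2/(k-1)}\leq E(n)^3$, while
$(2k)^3/p\leq E(n)$. Hence $T\geq nE(n)^{-12}$.

\medskip\noindent{\bf Case 2: $R<2k/\rho$.}
By Lemma~\ref{orbit}(i) we have $s\leq(4k/\rho)^{4k/\rho}\leq E(n)^{4/\rho}$.

Let $\gamma$ be the product of the $m$ conjugates in the class of $\alpha$. It is
fixed by the stabilizer of this class. So $\deg\gamma\leq s$ and
$\gamma\in\Q(\alpha)$. Also $h(\gamma)\leq mh(\alpha)$. The quotient
$\gamma/\alpha^m$ is a root of unity in $\Q(\alpha)$, so its order $N$ is at most
$2d^2\leq2n^2$.

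Put $\delta=\alpha^n/\beta$. It has degree at most $n\deg\beta$, and
$0<|\delta-1|\leq e^{-\theta n}/|\beta|$. A root of unity of such a degree has
order $O(n^2)$ and cannot be this close to $1$ without being equal to $1$. So
$\delta$ is not a root of unity. Since $\delta^{mN}=\gamma^{nN}\beta^{-mN}$, we get
\[
0<|\gamma^{nN}\beta^{-mN}-1|\leq e^{-\theta n/2}.
\]
Lemma~\ref{matveev}, with $\nu=s\deg\beta$ and $B=2n^3$, now gives
\[
\theta n/2\leq c\,s^5(1+mh(\alpha))\log n\leq c\,s^4\,T\log n.
\]
Hence $T\geq nE(n)^{-17/\rho}$ for large $n$.
\end{proof}

\section{Proofs of Theorem~\ref{main}, Corollary~\ref{poly} and
Theorem~\ref{geom}}\label{deduce}

The three results follow from one statement about Laurent polynomials. Let
$\gb=(g_1,\ldots,g_r)$ with $g_i\in K(\Cu)^*$, and let
\[
U=\sum_{\mg\in\cM}a_\mg\xg^\mg,\qquad a_\mg\in K^*,
\]
where $\cM\subset\Z^r$ is finite and non-empty. For $\cN\subseteq\cM$, let $U_\cN$
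be the corresponding subsum. If $P\in\Cu(\C)$ is not a zero or pole of any $g_i$,
let $\cM(P)$ be the set of $\mg\in\cM$ for which $|\gb^\mg(P)|$ is largest.

Suppose that $\cN\subseteq\cM$ lies on a line and has at least two elements. Then
we fix a representation
\begin{equation}\label{edge}
U_\cN=\xg^{\mg_0}Q(\xg^\eg),
\end{equation}
where $\mg_0\in\cN$, the vector $\eg$ is primitive and parallel to the line, and
$Q$ is a polynomial with $Q(0)\neq0$. We call $(\eg,\beta)$ an \emph{edge pair} of
$U$ if $\beta$ is a root of $Q$ for some such $\cN$. There are finitely many edge
pairs, and we enlarge $K$ so that it contains all the $\beta$.

\begin{proposition}\label{laurent}
Suppose that $\gb^{\mg-\mg'}$ is non-constant for all distinct $\mg,\mg'\in\cM$.
Suppose also that $\cM(P)$ lies on a line for all but finitely many
$P\in\Cu(\C)$. Then there are a finite set $F$ and $c>0$ with the following
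property. If $n\geq3$, $P\in\Cu(\Qb)\setminus F$ and $U(\gb(P)^n)=0$, then either
$d(P)\geq nE(n)^{-c}$, or $\gb^\eg(P)^n=\beta$ for some edge pair $(\eg,\beta)$.
\end{proposition}

\begin{proof}
Let $n$ be large. Let $S$ consist of the zeros and poles of the $g_i$ and of the
points where $\cM(P)$ does not lie on a line. We put the algebraic points of $S$
into $F$. Theorem~\ref{AMZ}, applied to a minimal vanishing subsum, shows that $P$
has bounded height. By Lemma~\ref{spread}, we may assume that at least half of the
conjugates of $P$ lie in a fixed compact set $\mathcal K\subset\Cu(\C)$ disjoint
from $S$.

Let $P_0\in\mathcal K$ and $\cN=\cM(P_0)$. There are $\eta>0$ and a neighbourhood
of $P_0$ on which
\[
|\gb^\mg|\leq e^{-\eta}|\gb^{\mg'}|\qquad
\text{for all }\mg\in\cM\setminus\cN\text{ and }\mg'\in\cN.
\]
Cover $\mathcal K$ by finitely many such neighbourhoods. One of them contains at
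least $d(P)/c$ conjugates $P'$ of $P$, and these also satisfy $U(\gb(P')^n)=0$.
The corresponding set $\cN$ has at least two elements, because a single dominant
term cannot be cancelled when $n$ is large.

Write $U_\cN$ as in \eqref{edge}, and put $\alpha=\gb^\eg(P)$ and
$\alpha'=\gb^\eg(P')$. Dividing the equation by $\gb^{\mg_0}(P')^n$, we find
$|Q(\alpha'^{\,n})|\leq ce^{-\eta n}$. Hence
\[
|\alpha'^{\,n}-\beta|\leq e^{-\theta n}
\]
for some root $\beta$ of $Q$, with a fixed $\theta>0$. The same $\beta$ occurs for
at least $d(P)/c$ of the conjugates.

If $\alpha'^{\,n}=\beta$ for one of them, then $\alpha^n=\beta$, because
$\beta\in K$. Otherwise \eqref{close} holds for a fixed positive proportion of the
conjugates of $\alpha$. Now $h(\alpha)$ is bounded and
$\deg\alpha\leq[K:\Q]\,d(P)$. So Theorem~\ref{approx} gives
$d(P)\geq nE(n)^{-c}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
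Apply Proposition~\ref{laurent} with $g_i=f_i$ and $U=\sum a_ix_i$. A set of unit
vectors lies on a line exactly when it has at most two elements. The second
alternative in the proposition says that two terms of \eqref{eq} cancel. As
$r\geq3$, this does not happen for a non-degenerate solution.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{poly}]
We first show that, for distinct $i,j,l$, the set where $|f_i|=|f_j|=|f_l|$ is
finite; compare \cite{PS}. Suppose that it is infinite. Let $Y$ be the plane curve
parametrized by $(f_i:f_j:f_l)$. Then $Y$ contains infinitely many fixed points of
the involution $(x:y:z)\mapsto(1/\bar x:1/\bar y:1/\bar z)$, so it is stable under
this involution.

At each place of $Y$, the orders of the three coordinates give a vector in
$\Z^3/\Z(1,1,1)$. The involution reverses these vectors. So the set of rays
spanned by the non-zero ones is stable under $-1$. We can read off these rays from
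the parametrization. By coprimality, they are the rays of two or three of the unit
vectors, together with at most one ray coming from $t=\infty$. But the opposites
of two unit vectors span two different rays, and neither is the ray of a unit
vector. This is a contradiction.

Now let $\xi$ be a root of $u_n$ with all $f_i(\xi)\neq0$. Split $u_n(\xi)$ into
minimal vanishing subsums. If one of them has at least three terms, we apply
Theorem~\ref{main} to it. Otherwise there are four distinct indices with
\[
(f_i/f_j)(\xi)^n=-a_j/a_i,\qquad (f_l/f_m)(\xi)^n=-a_m/a_l.
\]
Then the point $(f_i/f_j,f_l/f_m)(\xi)$ has height $O(1/n)$. It lies on a fixed
curve in $\Gm^2$ which, by coprimality, is not a translate of a subtorus. By
Zhang's theorem \cite{Zh}, such a curve has only finitely many points of
sufficiently small height. So for large $n$ the root $\xi$ lies in a fixed finite
set.
\end{proof}

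\begin{proof}[Proof of Theorem~\ref{geom}]
Let $\Cu$ be the smooth projective model of $X$, and let $g_1,\ldots,g_r$ be the
coordinate functions. Since $X$ is atoral, the hypotheses of
Proposition~\ref{laurent} hold for every non-zero $U$. Indeed, if $\cM(P)$ does
not lie on a line, then two independent characters, taken from a finite list, have
modulus $1$ at $P$.

Choose $U\neq0$ vanishing on $V$, and let $[n]P\in V$. By the proposition, we may
assume that $\gb^\eg(P)^n=\beta$ for one of finitely many pairs $(\eg,\beta)$.
After an automorphism of $\Gm^r$, we may take $\xg^\eg=x_1$. By hypothesis the
coset $\{x_1=\beta\}$ is not contained in $V$. So some $U_1$ vanishing on $V$ has
$U_2=U_1(\beta,x_2,\ldots,x_r)\neq0$.

We have $U_2(\gb(P)^n)=0$. Applying the proposition to $U_2$, we may assume that
also $\gb^{\eg'}(P)^n=\beta'$. Here $(\eg',\beta')$ lies in a finite set, and
$\eg'$ is independent of $\eg$.

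The first relation shows that $P$ has bounded height. Every conjugate $P'$ of $P$
satisfies
\[
|\gb^\eg(P')|=|\beta|^{1/n},\qquad |\gb^{\eg'}(P')|=|\beta'|^{1/n}.
\]
The set $S\subset\Cu(\C)$ where $|\gb^\eg|=|\gb^{\eg'}|=1$ is finite. By
compactness, for large $n$ all the $P'$ lie in any prescribed neighbourhood of
$S$. So $P$ lies in a fixed finite set, by Lemma~\ref{spread}.
\end{proof}

\section{Proof of Theorem~\ref{linear}}\label{lin}

The idea is as follows. If $d(P)/n$ is small, Liouville's inequality puts many
conjugates of $P$ exactly on some $\Gamma_{ij}$. There are only $O(n^{2/3})$ such
solutions, and this contradicts Theorem~\ref{main}.

\medskip\noindent{\bf Reductions.}
Let $n$ be large and let $P$ be a solution. Split the left side of \eqref{eq} into
minimal vanishing subsums. If they all have two terms, then $P$ lies in one of the
finite sets in (G1), because the $|a_i|$ are equal. Otherwise we pass to a subsum
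with at least three terms, which inherits the hypotheses. So we may assume that
$P$ is non-degenerate. By Theorem~\ref{AMZ} its height is bounded. By (G1),
Theorem~\ref{main} applies, and outside a finite set we have
\begin{equation}\label{34}
d(P)\geq n^{3/4}.
\end{equation}

Let $S$ consist of the zeros and poles of the $f_i$, the critical points of the
$f_i/f_j$, and the finite sets in (G1) and (G2). By Lemma~\ref{spread}, we may
assume that at least half of the conjugates of $P$ lie in a fixed compact set
$\mathcal K$ disjoint from $S$.

Let $P_0\in\mathcal K$. If one $|f_i(P_0)|$ exceeds all the others, then a
neighbourhood of $P_0$ contains no solutions for large $n$. Otherwise, by (G1), we
can renumber so that
\[
|f_1(P_0)|=|f_2(P_0)|>|f_3(P_0)|>|f_m(P_0)|\qquad(m>3).
\]
Near $P_0$ there are a local coordinate $s$, real at $P_0$, and a holomorphic
function $\phi$ such that
\[
f_1/f_2=e^{\ii s},\qquad f_3/f_2=e^{\ii\phi(s)}.
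\]
The curve $\Gamma_{12}$ corresponds to real $s$, and $\kappa_{123}=-\ii\phi''$.
For real $s$ put $\psi(s)=\operatorname{Re}\phi(s)$. Then
$\psi''=-\operatorname{Im}\kappa_{123}$, which is non-zero at $P_0$.

Choose $\eta>0$ and a closed disc $\cD$ in the coordinate $s$, centred at $P_0$
and of radius less than $1$, such that
\[
|f_3|\leq e^{-\eta}|f_2|,\qquad |f_m|\leq e^{-\eta}|f_3|\quad(m>3)
\]
on $\cD$, and such that $\psi''\neq0$ on its real diameter. On $\cD$, equation
\eqref{eq} takes the form
\begin{equation}\label{local}
X(s)-1=Y(s)(1+\varepsilon(s)),\qquad
X=-\frac{a_1}{a_2}e^{\ii ns},\quad Y=\frac{a_3}{a_2}e^{\ii n\phi(s)}.
\end{equation}
Here $\varepsilon$ is holomorphic, $|\varepsilon|\leq re^{-\eta n}$ and
$0<|Y|\leq e^{-\eta n}$.

Let $\cD'$ be the concentric open disc of half the radius. By compactness, one of
finitely many such discs $\cD'$ contains at least $\rho\,d(P)$ conjugates of $P$,
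with a fixed $\rho>0$.

\medskip\noindent{\bf Conjugates with $s$ not real.}
Put $\alpha=(f_1/f_2)(P)$. The conjugates of $P$ in $\cD'$ give distinct
conjugates $\alpha'=e^{\ii s}$ of $\alpha$. By \eqref{local} we have
$|\alpha'|^n=|X|=1+O(e^{-\eta n})$. So if $s$ is not real, then
\[
0<|\alpha'\overline{\alpha'}-1|\leq e^{-\eta n}.
\]
Now $\overline{\alpha'}$ is also a conjugate of $\alpha$. By
Lemma~\ref{liouville}(ii), the number of these conjugates is at most
$c\,d(P)^2/n$.

\medskip\noindent{\bf Solutions with $s$ real.}
We show that there are $O(n^{2/3})$ of them in $\cD'$.

First, any two are more than $1/n$ apart. Indeed, by Cauchy's estimate the right
side of \eqref{local} has derivative $O(e^{-\eta n})$ on $\cD'$. On the other
hand, $|X(s)-X(s')|\geq n|s-s'|/2$ for real $s,s'$ with $|s-s'|\leq1/n$.

Next, at a real solution we have $X=e^{\ii\delta}$ with $\delta$ real and
$0<|\delta|\leq ce^{-\eta n}$. Then $X-1=2\ii e^{\ii\delta/2}\sin(\delta/2)$, so
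$\arg Y$ is within $O(e^{-\eta n})$ of $\pi/2+\pi\Z$. It follows that the points
$(s,\psi(s))$ lie within $O(e^{-\eta n})$ of a single translate of the lattice
$(\pi/n)\Z^2$.

Take three real solutions $s_1<s_2<s_3$, and let $J$ be the determinant with rows
$(1,s_\nu,\psi(s_\nu))$. By what we have just seen, $J$ is within
$O(e^{-\eta n})$ of $(\pi/n)^2\Z$. By the mean value theorem for divided
differences,
\[
J=\tfrac12\psi''(s^*)(s_2-s_1)(s_3-s_1)(s_3-s_2)
\]
for some $s^*\in(s_1,s_3)$. So $|J|\geq n^{-3}/c$, and the nearest point of
$(\pi/n)^2\Z$ cannot be $0$. Thus $|J|\geq n^{-2}$. Since also
$|J|\leq c(s_3-s_1)^3$, we get $s_3-s_1\geq n^{-2/3}/c$. This gives the bound
$O(n^{2/3})$.

\medskip\noindent{\bf Conclusion.}
Adding the two counts, we obtain
\[
\rho\,d(P)\leq c\,d(P)^2/n+c\,n^{2/3}.
\]
By \eqref{34}, the last term is at most $\rho\,d(P)/2$ for large $n$. Hence
$d(P)\geq n/c$.

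Finally, for large $n$ the left side of \eqref{eq} is a non-zero function, as one
sees at a point where one term dominates. It has $O(n)$ zeros, so the solutions
form a bounded number of Galois orbits. \qed

\end{document}
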